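\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Char}{\mathcal P}
\newcommand{\Filt}{\mathcal F}
\newcommand{\Dep}{\mathcal D}
\newcommand{\Low}{\mathcal E}
\newcommand{\CFa}{\widehat{CF}}
\newcommand{\HFa}{\widehat{HF}}
\newcommand{\HFKa}{\widehat{HFK}}
\newcommand{\alphas}{\boldsymbol\alpha}
\newcommand{\betas}{\boldsymbol\beta}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\kk}{\mathbf k}
\newcommand{\qq}{\mathbf q}

\title{The knot filtration and the coefficient field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the concordance invariant $\tau$ from knot Floer homology
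depends on the characteristic of the coefficient field, and we determine
exactly how it can do so. Every integer-valued function of the
characteristic which agrees at almost all primes with its value at zero is
realized by a knot. The knot can be taken to have trivial Alexander
polynomial and the least genus permitted by the adjunction inequality. We
prove the corresponding result for correction terms of homology spheres.
The main step places the homology of an arbitrary finite complex in an
extremal knot Floer group, with control over the map to $\HFa(S^3)$.
\end{abstract}

\maketitle

\section{Introduction}

Our aim is to determine how two basic numerical invariants of Heegaard
Floer theory depend on the choice of coefficients. The main theorem of
Ozsv\'ath and Szab\'o's paper~\cite{Knots}, found independently by
Rasmussen~\cite{Ras}, assigns to a knot $K\subset S^3$ a filtration
$$\dots\subset\Filt(K,s)\subset\Filt(K,s+1)\subset\dots\subset\CFa(S^3)$$
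which is well defined up to filtered chain homotopy equivalence over $\Z$.
In applications to concordance one usually tensors with a field first. We
shall see that each prime retains information which is lost at all the
others. We state the results on numerical invariants first, and then the
realization theorem which lies behind them.

\subsection{The invariants $\tau$ and $d$}

Let $\Char=\{0,2,3,5,\dots\}$ be the set of characteristics of fields, and
write $\F_0=\Q$. For $p\in\Char$, let $\tau_p(K)$ be the least $s$ for which
$$H_*(\Filt(K,s);\F_p)\longrightarrow\HFa(S^3;\F_p)\cong\F_p$$
is non-zero~\cite{Tau,Ras}. Any other field of characteristic $p$ gives the
same number. Call a function $f$ on $\Char$ \emph{almost constant} if
$f(p)=f(0)$ for all but finitely many $p$.

\begin{theorem}\label{thm:Tau}
A function $f\colon\Char\to\Z$ has the form $f(p)=\tau_p(K)$ for some knot
$K\subset S^3$ if and only if it is almost constant. In that case, $K$ can
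be chosen with Alexander polynomial $1$ and with Seifert genus equal to
$\max_p|f(p)|$.
\end{theorem}

No smaller genus is possible, by the adjunction
inequality~\cite[Theorem~5.1]{Knots}. As an example, there is a genus one
knot with $\tau_2=1$, $\tau_3=-1$ and $\tau_0=0$.

For an integer homology sphere $Y$, let $d_p(Y)$ be the correction
term~\cite{AbsGraded} over $\F_p$, that is, the least degree in which
$HF^\infty(Y;\F_p)\to HF^+(Y;\F_p)$ is non-zero.

\begin{theorem}\label{thm:D}
A function $f\colon\Char\to\Z$ has the form $f(p)=d_p(Y)$ for some integer
homology sphere $Y$ if and only if it is almost constant and takes even
values. If these values lie in $\{0,2\}$, then $Y$ can be chosen to be
$-1$ surgery on a knot of genus at most one.
\end{theorem}

\begin{cor}\label{cor:Independent}
The homomorphisms $\tau_p$, $p\in\Char$, are linearly independent on the
smooth concordance group of topologically slice knots. The homomorphisms
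$d_p$ are linearly independent on the integral homology cobordism group.
Each of the families $(\tau_p)$ and $(d_p/2)$ defines a split surjection
onto a free Abelian group of infinite rank.
\end{cor}

\subsection{The realization theorem}

If $K$ has genus $g$, then $\HFKa(K,-g)$ is the homology of $\Filt(K,-g)$,
and so it has a natural map to $\HFa(S^3)$. We can model this map on a
simplicial complex. Recall that a complex is \emph{flag} if every set of
pairwise adjacent vertices spans a simplex. Every barycentric subdivision
is flag.

\begin{theorem}\label{thm:Realize}
Let $X$ be a non-empty finite flag complex with
$\widetilde H_*(X;\Z)\neq0$, and let $\sigma$ be a maximal simplex of $X$.
There is a knot $K\subset S^3$, whose genus we denote by $g$, with the
following properties.
\begin{enumerate}
\item For every commutative ring $\Lambda$ there is a splitting
$$\HFKa_*(K,-g;\Lambda)\cong
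\widetilde H_{*+\dim\sigma}(X;\Lambda)\oplus H'_*.$$
The natural map to $\HFa(S^3;\Lambda)\cong\Lambda$ vanishes on $H'$, and
sends the class of a cycle in $X$ to the coefficient of $\sigma$ in that
cycle.
\item Suppose that the link of some vertex $v\in\sigma$ carries an
integral reduced cycle in which $\sigma-\{v\}$ has coefficient $\pm1$.
Then $\tau_p(K)\leq-g+1$ for all $p\in\Char$.
\end{enumerate}
\end{theorem}

Section~\ref{sec:Prelim} fixes conventions. In Section~\ref{sec:Blocks} we
show that certain subcomplexes of $\CFa(S^3)$ are the lowest terms of knot
filtrations. In Section~\ref{sec:Diagram} we build a Heegaard diagram from
$(X,\sigma)$ and prove Theorem~\ref{thm:Realize}. Applying it to Moore
spaces in Section~\ref{sec:Examples} gives Theorem~\ref{thm:Tau}, apart
from the assertions about the genus and the Alexander polynomial. These
require the satellite inequalities of Section~\ref{sec:Satellites}. The
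remaining statements above are deduced in Section~\ref{sec:GenusOne}.

\subsection{Further remarks}

The closest earlier work is that of Cheng, Li and Wang~\cite{CLW}. They
construct knots in $S^3$, and homology spheres, whose Floer homology has a
$\Z/n\Z$ summand. They do so by realizing the chain complexes of certain
simplicial complexes, associated to bipartite graphs, as summands of grid
complexes. (Torsion for a surface times a circle had been found by Jabuka
and Mark~\cite{JM}.) Thus the ranks of the Floer groups were known to
depend on the field. This does not decide the matter for $\tau$ or $d$,
since a summand of $\HFKa$ need not interact with the generator of
$\HFa(S^3)$. Theorem~\ref{thm:Realize} controls that interaction; it also
allows any complex, and locates its homology in the extremal Alexander
grading. We know of no earlier example in which $\tau$ or $d$ depends on
the field. The existence of infinite-rank summands as in
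Corollary~\ref{cor:Independent} was known from other
homomorphisms~\cite{Hom,DHST}.

In Khovanov homology, Seed found that Rasmussen's invariant depends on the
field. The analogue of the realization problem solved here was raised by
Lipshitz and Sarkar~\cite[Question~6.2]{LS}; see~\cite{Schuetz,LZ} for
further results. Independence complexes of graphs, which we use below,
also occur in extremal Khovanov homology~\cite{GMS}.

Several of our tools are adapted from elsewhere. The blocks of
Section~\ref{sec:Blocks} follow the Heegaard diagrams built from Seifert
surfaces in~\cite{Contact,Ni,BVV}. The construction of
Section~\ref{sec:Diagram} was guided by sutured Floer
homology~\cite{Juhasz}, and by the partial open books and bypass
attachments of~\cite{HKM}, although no theorem from those two papers is
used. Over $\F_2$, sharper forms of the satellite calculation in
Section~\ref{sec:GenusOne} are due to Hedden~\cite{Hedden} and
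Levine~\cite{Levine}.

We do not decide whether the property of being an $L$-space depends on the
field, nor do we determine which filtered complexes over $\Z$ come from
knots.

\section{Preliminaries}\label{sec:Prelim}

\subsection{Heegaard diagrams}

Complexes are over $\Z$ unless coefficients are indicated. For $S^3$, the
coherent orientation system is unique up to equivalence~\cite{HolDisk}. We
regard a generator $\x$ of a diagram $(\Sigma,\alphas,\betas,w)$ as a set
of points in $\Sigma$. If $D$ is a domain from $\x$ to $\y$, the part
$\partial_\alpha D$ of its boundary lying on $\alphas$ is a one-chain with
boundary $\y-\x$. Only non-negative domains have holomorphic
representatives.

We need one holomorphic count~\cite[Lemma~9.11]{Ras}. Suppose that $D$ is
an embedded disk with $2n$ convex corners, lying alternately in $\x$ and
$\y$, and that it contains no other point of $\x$ or $\y$. Then
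\begin{equation}\label{eq:Polygon}
\mu(D)=1\qquad\text{and}\qquad\#\widehat{\mathcal M}(D)=\pm1.
\end{equation}
(In the cylindrical formulation~\cite{Lipshitz}, a representative is a
holomorphic map from $D$ to a strip whose real part is $0$ and $1$ on
alternate sides. Up to translation there is exactly one.)

A second basepoint $z$ determines a knot $K$, made from an arc joining $w$
to $z$ in $\Sigma-\alphas$ and another in $\Sigma-\betas$, pushed into the
respective handlebodies. The Alexander grading satisfies
\begin{equation}\label{eq:Alex}
A(\x)-A(\y)=n_z(D)-n_w(D)
\end{equation}
by~\cite[Lemma~2.5]{Knots}, and $\Filt(K,s)$ is spanned by the generators
with $A\leq s$.

\subsection{Invariants over a field}

The proofs of the following standard facts apply over any
field~\cite{Tau,AbsGraded}. Each $\tau_p$ is a concordance invariant which
is additive under connected sum and changes sign under reflection. It
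equals $1$ on the right-handed trefoil, and $|\tau_p|$ is at most the
genus. Each $d_p$ is an even-valued homology cobordism invariant which is
additive and changes sign under orientation reversal.

\begin{lemma}\label{lemma:Generic}
The functions $p\mapsto\tau_p(K)$ and $p\mapsto d_p(Y)$ are almost constant.
\end{lemma}

\begin{proof}
An integer matrix has the same rank over $\F_p$ as over $\Q$ for all but
finitely many $p$. Consider a chain map between free complexes which are
finitely generated in each degree. The rank of its map on homology in a
given degree is determined by the ranks of finitely many integer matrices.
For $\tau$, only finitely many inclusions $\Filt(K,s)\subset\CFa$ and
finitely many degrees are involved. For $d$, the map $CF^\infty\to CF^+$
is an isomorphism in all high degrees and zero in all low ones, so again
only finitely many degrees are involved.
\end{proof}

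\subsection{Signs}

Write $\widetilde C(X)$ for the augmented chain complex of a simplicial
complex $X$. The next observation spares us from computing the signs in
Equation~\eqref{eq:Polygon}.

\begin{lemma}\label{lemma:Signs}
Let a chain complex have a basis $\{\x_s\}$ indexed by the simplices of
$X$, including the empty one, and suppose that
$\partial\x_s=\sum_{v\in s}\pm\x_{s-\{v\}}$. Then it is isomorphic to
$\widetilde C(X)$ by a map sending each $\x_s$ to $\pm s$.
\end{lemma}

\begin{proof}
Choose the signs by induction on $|s|$. Once this has been done for the
proper faces of $s$, the element $\partial\x_s$ corresponds to a
top-dimensional reduced cycle in the boundary of $s$, with coefficients
$\pm1$. The only such cycles are $\pm\partial s$.
\end{proof}

\section{Seifert surfaces in the Heegaard surface}\label{sec:Blocks}

Throughout this section, $(\Sigma,\alphas,\betas)$ is a Heegaard diagram
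for $S^3$.

\begin{lemma}\label{lemma:Count}
Let $R\subset\Sigma$ be a compact subsurface whose boundary is one circle,
in general position with respect to $\alphas\cup\betas$. Let
$w,z\in\partial R$ be points such that, in the boundary orientation, the
arc from $w$ to $z$ misses $\alphas$ and the arc from $z$ to $w$ misses
$\betas$. Then every domain $D$ from $\x$ to $\y$ satisfies
$$n_z(D)-n_w(D)=|\y\cap R|-|\x\cap R|.$$
\end{lemma}

\begin{proof}
Travel along $\partial R$ from $z$ to $w$. This path misses $\betas$ and
contains all of $\partial R\cap\alphas$. The multiplicity of $D$ falls by
one at each strand of $\partial_\alpha D$ which enters $R$, and rises by
one at each strand which leaves. The net number of entering strands is
$|\y\cap R|-|\x\cap R|$.
\end{proof}

In this situation, the knot determined by $w$ and $z$ is $\partial R$. By
Equation~\eqref{eq:Alex}, the function $A(\x)+|\x\cap R|$ is constant.

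\subsection{Blocks}

For $h\geq1$ we define a model surface $T$. Begin with the rectangle
$[0,4h+1]\times[0,1]$, with its usual orientation. For $j=1,\dots,h$,
attach orientably one band with feet at $(4j-3,1)$ and $(4j-1,1)$, and a
second with feet at $(4j-2,1)$ and $(4j,1)$. The result has genus $h$ and
connected boundary. Number the bands in the order listed.

Let $a_i$ be the cocore of the $i$th band. Let $b_i$ be its core, extended
by two vertical segments to the bottom of the rectangle. The only
crossings among these arcs are the points $c_i=a_i\cap b_i$. Each of the
two families of arcs is a basis for $H_1(T,\partial T)$, and cuts $T$ into
a disk. Let $w_T$ and $z_T$ be the midpoints of the left and right sides
of the rectangle. Going around $\partial T$, we meet $w_T$, then all the
ends of the $b_i$, then $z_T$, and then all the ends of the $a_i$.

\begin{defn}
A \emph{block} is an orientation-preserving embedded copy $T\subset\Sigma$
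of a model surface which meets $\alphas$ exactly in the $a_i$ and $\betas$
exactly in the $b_i$, no two of these arcs lying on the same circle. A
\emph{system of blocks} for the basepoint $w$ is a collection of disjoint
blocks, no two meeting the same attaching circle, together with an arc
from $w$ to each $w_T$. These arcs meet each other only at $w$, meet the
blocks only at their endpoints, and miss $\alphas\cup\betas$.
\end{defn}

Given a system of blocks, let the \emph{depth} $\delta(\x)$ be the number
of the points $c_i$, taken over all the blocks, which do not belong to
$\x$. Let $\Dep_n\subset\CFa$ be spanned by the generators of depth at
most $n$. If $D$ is a domain from $\x$ to $\y$ with $n_w(D)=0$, then
Lemma~\ref{lemma:Count}, applied to each block, gives
\begin{equation}\label{eq:Depth}
\delta(\x)-\delta(\y)=\sum_T n_{z_T}(D).
\end{equation}
Hence each $\Dep_n$ is a subcomplex.

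\begin{prop}\label{prop:Merge}
Given a system of blocks, there are a doubly-pointed diagram for a knot
$K\subset S^3$, an integer $a$ with $\Filt(K,a-1)=0$, and a chain homotopy
equivalence $\Psi$ from $\CFa$ of the given diagram to $\CFa$ of the new
one, such that
\begin{itemize}
\item $\Psi(\Dep_n)\subset\Filt(K,a+n)$ for all $n\geq0$, and
\item $\Psi\colon\Dep_0\to\Filt(K,a)$ is a chain homotopy equivalence.
\end{itemize}
If there is only one block $T$, then $K$ is isotopic to $\partial T$.
\end{prop}

\begin{proof}
Let $R$ be a regular neighborhood of the union of the blocks and the
connecting arcs. Let $r$ be its genus, and let $K=\partial R$. Exactly
$2r$ circles of each family meet $R$. Move $w$, within its region, to a
nearby point of $K$. We can number the blocks $T_1,\dots,T_m$ so that $K$,
starting from $w$, crosses the $\beta$-circles of $T_1$, then the
$\alpha$-circles of $T_1$, then the $\beta$-circles of $T_2$, and so on.

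Take a thin annular neighborhood of $K$, disjoint from the blocks, and
delete from it a neighborhood of the transverse segment through $w$. The
result is a rectangle which the attaching circles cross in parallel
segments. By an isotopy of $\betas$ supported there, bend each
$\beta$-segment backwards along $K$ into a V, keeping the $\beta$-segments
disjoint, until all of $\betas\cap K$ precedes all of $\alphas\cap K$.
Every new crossing is between an $\alpha$-circle of some $T_i$ and a
$\beta$-circle of some $T_j$ with $i<j$. Place $z$ on $K$, after
$\betas\cap K$ and before $\alphas\cap K$.

The isotopy avoids $w$, the blocks and the connecting arcs. As in the
proof of~\cite[Theorem~3.1]{Knots}, it induces a chain homotopy
equivalence $\Psi$. This map, its homotopy inverse and the homotopies all
count disks with $n_w=0$ and every $n_{z_T}\geq0$.
Equation~\eqref{eq:Depth} holds for these disks as well, since no circle
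moves near a block. So $\Psi$ is a filtered homotopy equivalence with
respect to depth.

In the new diagram, Lemma~\ref{lemma:Count} applies to $R$. It gives an
integer $a$ with
$$A(\x)=a+2r-|\x\cap R|.$$
Since $2r-\delta(\x)\leq|\x\cap R|\leq2r$, we get
$a\leq A(\x)\leq a+\delta(\x)$.

It remains to see that $A(\x)=a$ implies $\delta(\x)=0$. If $A(\x)=a$,
then each $\alpha$-circle meeting $R$ has its point of $\x$ in $R$. The
only crossings in $R$ on the $\alpha$-circles of $T_m$ are the points
$c_i$ of $T_m$. These points therefore belong to $\x$, and they occupy all
the $\beta$-circles of $T_m$. The same argument now applies to $T_{m-1}$,
and so on down to $T_1$.
\end{proof}

\section{Heegaard diagrams from simplicial complexes}\label{sec:Diagram}

Fix $X$ and $\sigma$ as in Theorem~\ref{thm:Realize}. We first construct a
diagram on a surface with boundary, with one polygonal region for each
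vertex of a complex $X'\supset X$. We then show that it describes a
product, close it up to a diagram for $S^3$, and compute the differential.

\subsection{The polygons}

Let $G$ be the graph with the same vertices as $X$, in which two vertices
are adjacent when they do \emph{not} span an edge of $X$. Since $X$ is
flag, its simplices are the independent sets of $G$. Since $X$ is not a
cone, $G$ has no isolated vertex. Since $\sigma$ is maximal, each vertex
outside $\sigma$ is adjacent in $G$ to a vertex of $\sigma$.

Order the edges of $G$ linearly, putting those which meet $\sigma$ first.
This induces a cyclic order on the edges at each vertex. At every
$v\in\sigma$, insert a new edge into the cyclic order immediately after
each edge of $G$. Each new edge ends at its own new vertex $t$, which we
call a \emph{whisker} at $v$; we denote the edge by $e_t$. Give $t$ also a
half-edge $f_t$, whose only endpoint is $t$.

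Call the resulting graph $G'$, and let $X'$ be its complex of independent
sets (half-edges impose no condition). Then $X$ is the subcomplex of $X'$
consisting of the simplices without whiskers, and $\sigma$ is still
maximal in $X'$. From now on, the edges of $G'$ include the half-edges.

For a vertex $v$ of $G'$ with $n$ edges, take an oriented $2n$-gon $P_v$.
Label its sides, in the boundary orientation, by
$\alpha_e,\beta_e,\alpha_{e'},\beta_{e'},\dots$, where $e,e',\dots$ are the
edges at $v$ in cyclic order. Denote the corner between $\alpha_e$ and
$\beta_e$ by $k_e$, and the next corner, between $\beta_e$ and
$\alpha_{e'}$, by $q_{v,e}$. Write $\kk_v$ and $\qq_v$ for the sets of
corners of $P_v$ of these two kinds. Thus
\begin{equation}\label{eq:Corners}
\partial(\partial_\alpha P_v)=\kk_v-\qq_v.
\end{equation}
We assemble a surface $\Sigma_0$ in three steps.

\emph{Step 1.} For each edge $e$ with two endpoints $u$ and $v$, join
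$P_u$ and $P_v$ at $k_e$, so that they occupy opposite quadrants at a
transverse crossing. Thicken the union of the polygons to an oriented
surface. The sides labeled $\alpha_e$ form one arc, which we extend at
both ends to the boundary. We do the same for $\beta_e$.

\emph{Step 2.} In the model block of genus one, the region containing
$z_T$ is a triangle $\Delta$. It has a corner at $c_2$ and sides on $a_2$,
$b_2$ and $\partial T$, and its oriented boundary arrives at $c_2$ along
$a_2$. For each whisker $t$, cut off a neighborhood of the corner
$k_{f_t}$, along an arc which crosses each of $\alpha_{f_t}$ and
$\beta_{f_t}$ once. In its place glue a genus one block $T_t$, along an
interval of $\partial T_t$ slightly larger than the side of $\Delta$. Do
this so that $a_2$ continues $\alpha_{f_t}$ and $b_2$ continues
$\beta_{f_t}$. Now $\Delta$ is the tip of the quadrilateral $P_t$, and
$c_2$ is the corner $k_{f_t}$.

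\emph{Step 3.} Close each arc, including the arcs $a_1$ and $b_1$ in each
$T_t$, to a circle by attaching a band at its two ends. Call the two
families of circles $\alphas$ and $\betas$. Attach further bands, disjoint
from the circles, until the boundary is connected, and take the boundary
sum with a punctured torus. All of these attachments are orientable and
avoid the points $w_{T_t}$. Finally, add a collar to the boundary. Choose
a point $w$ in the collar, and disjoint arcs in the collar from $w$ to
each $w_{T_t}$ and to a boundary point $w_0$.

Let $Z\subset\Sigma_0$ be the union of these arcs and the blocks $T_t$.
The crossings of $\alphas$ with $\betas$ are the corners of the polygons
and the point $c_1$ of each $T_t$. Every component of
$\Sigma_0-\alphas-\betas$ other than the polygons meets the boundary.
Since the boundary is connected, there is only one such component.

\subsection{The diagram describes a product}

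Let $M$ be obtained from $\Sigma_0\times[-1,1]$ by attaching two-handles
along $\alphas\times\{-1\}$ and $\betas\times\{1\}$.

\begin{lemma}\label{lemma:Product}
There is a surface $S$ of genus $h\geq1$, with connected boundary, for which
$(M,\partial\Sigma_0\times[-1,1])\cong(S,\partial S)\times[-1,1]$.
\end{lemma}

\begin{proof}
We remove all the circles by isotopies, handleslides and
destabilizations, none of which changes this pair. Call a circle
\emph{free} if it meets the other family in exactly one point. A free
circle can be cancelled against the circle it meets, without changing the
crossings among the remaining circles. Indeed, if $\alpha$ is free and
meets $\beta$, we slide the other $\alpha$-circles off $\beta$ over
$\alpha$, and then destabilize.

Let $t$ be a whisker at $v$, and write $e=e_t$ and $f=f_t$. First cancel
the two circles through the point $c_1$ of $T_t$. The only crossings on
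$\alpha_f$ are two corners of $P_t$. Slide $\alpha_e$ over $\alpha_f$,
along an arc across $P_t$. This creates two crossings, and it divides the
quadrilateral into two bigons, one with a side on $\beta_e$ and one with a
side on $\beta_f$. Remove both bigons by an isotopy. The net effect is to
delete the two corners of $P_t$ which lay on $\alpha_e$. Now $\beta_f$ is
free, and we cancel it against $\alpha_f$.

After this has been done for every whisker, each $\alpha_{e_t}$ and each
$\beta_{e_t}$ is free. The first meets $\beta_{e^-}$ and the second meets
$\alpha_{e^+}$, where $e^-$ and $e^+$ are the edges of $G$ before and
after $e_t$ in the cyclic order. An edge of $G$ which meets $\sigma$ has
exactly one endpoint there, so it occurs exactly once as an $e^-$ and once
as an $e^+$. Cancelling all these pairs leaves only the circles $\alpha_e$
and $\beta_e$ for the edges $e$ of $G$ which are disjoint from $\sigma$.

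Apart from the $k_e$, the remaining crossings are points
$q_{u,e}\in\beta_e\cap\alpha_{e'}$, where $u\notin\sigma$ and $e'$ follows
$e$ at $u$. The least edge at $u$ meets $\sigma$, so it is not $e'$.
Therefore $e<e'$. It follows that $\alpha_e$ is free for the least
remaining edge $e$. Cancel it against $\beta_e$, and repeat until no
circles are left. The punctured torus added in Step~3 ensures that
$h\geq1$.
\end{proof}

These moves served only to identify $M$. We now return to the original
circles.

\subsection{Closing the diagram}

Let $J$ be the connected sum of $h$ left-handed trefoils, and let $T_0$ be
its fiber surface. By Lemma~\ref{lemma:Product}, there is an
orientation-preserving identification
$$S^3=(T_0\times[-1,1])\cup M$$
which matches $\partial T_0\times[-1,1]$ with
$\partial\Sigma_0\times[-1,1]$. Let $\Sigma=T_0\cup\Sigma_0$ be the union
of the middle levels, oriented compatibly with $\Sigma_0$. Identify $T_0$
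with the model block of genus $h$, preserving orientation, so that
$w_{T_0}=w_0$.

Let $\Sigma_0^\alpha$ be the result of surgering $\Sigma_0$ along
$\alphas$. The lower half of $M$ is $\Sigma_0^\alpha\times I$ with
one-handles attached, whose belt circles are the $\alpha$-circles. Hence
the lower side of $\Sigma$ is a handlebody, and the disks
$a_i\times[-1,0]$ in $T_0\times[-1,0]$ extend across
$\Sigma_0^\alpha\times I$ to compressing disks for it. Their boundaries
are circles $\alpha'_i=a_i\cup a'_i$, where the arcs $a'_i$ cut
$\Sigma_0^\alpha$ into a disk. We may move the $a'_i$ by any isotopy
relative to the boundary, provided that they end up disjoint from the
surgery disks.

Each $T_t$, cut along its arcs $a_1$ and $a_2$, is a disk. Four surgery
disks are attached to it, each along one arc. So in $\Sigma_0^\alpha$, the
surgery disks together with what remains of $Z$ form a disjoint union of
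contractible sets, meeting the boundary only at $w_0$. We choose the
$a'_i$ to miss these sets. In the same way, we obtain circles
$\beta'_i=b_i\cup b'_i$ for the upper handlebody which miss $Z$.

The complement in $\Sigma_0$ of $Z$, $\alphas$ and the $a'_i$ is
connected. Push two fingers out of each $a'_i$, one from each side,
through this complement, until their tips lie in the region containing
$w$ (compare~\cite{SW}). After this isotopy:
\begin{itemize}
\item[$(*)$] each $\alpha'_i$ has the region containing $w$ on its left at
some point, and on its right at some other point.
\end{itemize}
We now have a Heegaard diagram
$(\Sigma,\alphas\cup\alphas',\betas\cup\betas',w)$ for $S^3$, in which
$T_0$ and the $T_t$ form a system of blocks.

\subsection{The differential}

Let $\Low\subset\CFa$ be spanned by the generators which contain all the
points $c_i$ of $T_0$. This is the subcomplex of depth zero for the system
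consisting of $T_0$ alone. Those points occupy all of $\alphas'$ and
$\betas'$. We omit them from the notation, and identify the generators of
$\Low$ with those of $(\Sigma_0,\alphas,\betas)$.

\begin{lemma}\label{lemma:Differential}
The differential on $\Low$ is
$$\partial\x=\sum_{\{v\,\mid\,\qq_v\subset\x\}}
\pm\big((\x-\qq_v)\cup\kk_v\big).$$
\end{lemma}

\begin{proof}
Let $D\geq0$ be a domain with $n_w(D)=0$ from $\x$ to $\y$, both in
$\Low$. As $\x$ and $\y$ agree on $\alpha'_i$, the part of $\partial D$ on
this circle is a multiple $m_i\alpha'_i$. By $(*)$, both $m_i$ and $-m_i$
occur as multiplicities of $D$, so $m_i=0$. The part of $\partial D$ on
$\beta'_i$ is likewise a multiple $\ell_i\beta'_i$. Restricting $D$ to
$T_0$ shows that $\sum\ell_i[b_i]=0$ in $H_1(T_0,\partial T_0)$, so every
$\ell_i$ vanishes.

Thus $D$ is constant on each component of $\Sigma-\alphas-\betas$. The
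only component which is not a polygon contains $w$, and so
$D=\sum n_vP_v$ with $n_v\geq0$. Each point of $\qq_v$ is a corner of just
one polygon. Equation~\eqref{eq:Corners} therefore shows that $n_v\leq1$,
and that $\qq_v\subset\x$ whenever $n_v=1$.

The sets $\qq_v$ and $\kk_v$ occupy the same circles, so replacing the
first by the second turns a generator into a generator. Hence $D$ is a
juxtaposition of $\sum n_v$ polygons, to each of which
Equation~\eqref{eq:Polygon} applies. It has index one exactly when it is a
single polygon, and it then contributes $\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Realize}]
For a simplex $s$ of $X'$, possibly empty, let $\x_s$ consist of the sets
$\qq_v$ for $v\in s$, the points $k_e$ for the edges $e$ not meeting $s$,
and the point $c_1$ of each $T_t$. This is a generator of $\Low$, because
$s$ is independent in $G'$. By Lemma~\ref{lemma:Differential},
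$$\partial\x_s=\sum_{v\in s}\pm\x_{s-\{v\}}.$$
Conversely, suppose that $\x_s$ occurs in $\partial\x$, as the term for a
vertex $v$. Then $\kk_v\subset\x_s$, so $v$ neither lies in $s$ nor has a
neighbor there, and $\x=\x_{s\cup\{v\}}$. Using Lemma~\ref{lemma:Signs},
we obtain a splitting of chain complexes
$$\Low\cong\widetilde C(X')\oplus\Low',$$
where $\Low'$ is spanned by the other generators.

Let $\phi\colon\Low\to\Z$ be zero on $\Low'$, and take the coefficient of
$\sigma$ on $\widetilde C(X')$. It is a chain map, since $\sigma$ is
maximal. Choose one whisker $t_v$ at each $v\in\sigma$. The join of the
zero-spheres $\{v,t_v\}$ is a sphere in $X'$ which contains $\sigma$, and
$\phi$ takes the value $\pm1$ on its fundamental cycle. So $\phi$ is onto
in homology.

By Proposition~\ref{prop:Merge} for the single block $T_0$, the subcomplex
$\Low$ is equivalent to a term $\Filt(J,a_0)$ with $\Filt(J,a_0-1)=0$. Its
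homology is non-zero, so it is the first term of the filtration for $J$
with non-zero homology. By the trefoil calculation and the K\"unneth
formula~\cite[Proposition~6.2 and Theorem~7.1]{Knots}, that term has
homology $\Z$, mapping isomorphically to $\HFa(S^3)$. Therefore both maps
in
$$\Z\stackrel{\phi}{\longleftarrow}\Low\longrightarrow\CFa(S^3)$$
are quasi-isomorphisms. The complexes are free and finitely generated, so
this remains true with any coefficients. In other words, the class in
$\HFa(S^3;\Lambda)\cong\Lambda$ of a cycle in $\Low\otimes\Lambda$ is its
image under $\phi$. It also follows that $\x_\sigma$ has Maslov grading
zero, and hence that $\x_s$ has grading $|s|-|\sigma|$.

Now apply Proposition~\ref{prop:Merge} to the full system of blocks, to
obtain $K$ and $a$. The depth of $\x_s$ is the number of whiskers in $s$,
so
$$\Dep_0=\widetilde C(X)\oplus(\Dep_0\cap\Low').$$
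Since $\Filt(K,a-1)=0$, the homology of this complex is $\HFKa(K,a)$, and
its map to $\HFa(S^3)$ is induced by $\phi$. The group $\HFKa(K,a;\Z)$ is
non-zero by our hypothesis on $X$. The lowest Alexander grading supporting
knot Floer homology is minus the genus~\cite{Genus}, so $a=-g$. This
proves (1).

For (2), let $\zeta$ be the given cycle in the link of $v$. The only
neighbor of $t_v$ in $G'$ is $v$, so the suspension $(v-t_v)*\zeta$ is a
cycle in $X'$. It lies in $\Dep_1$, and $\phi$ takes the value $\pm1$ on
it. Thus $\Filt(K,a+1)$ contains a cycle which generates $\HFa(S^3;\Z)$,
and $\tau_p(K)\leq a+1$ for all $p$.
\end{proof}

\section{Examples}\label{sec:Examples}

\begin{prop}\label{prop:Moore}
For each prime $\ell$ there is a knot $K_\ell$, of some genus $g$, with
$$\tau_p(K_\ell)=\begin{cases}-g&\text{if }p=\ell,\\
-g+1&\text{otherwise.}\end{cases}$$
\end{prop}

\begin{proof}
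Let $X$ be a flag triangulation of the space obtained by attaching a disk
to a circle by the $\ell$-fold covering map. Its reduced homology is
$\Z/\ell\Z$. Let $v$ be a vertex in the open disk, and let $\sigma$ be a
triangle containing $v$. Take $K_\ell$ to be the knot given by
Theorem~\ref{thm:Realize}.

A two-cycle in $X$ has the same coefficient on all the coherently oriented
triangles of the disk. The sum of these triangles has boundary $\ell$
times the circle. So $\sigma$ occurs in a cycle over $\F_p$ if and only if
$p=\ell$. By part (1) of the theorem, $\tau_p(K_\ell)=-g$ if $p=\ell$, and
$\tau_p(K_\ell)>-g$ otherwise. The link of $v$ is a circle containing the
edge $\sigma-\{v\}$, so part (2) completes the proof.
\end{proof}

\begin{cor}\label{cor:AllFunctions}
Every almost constant function $\Char\to\Z$ is $p\mapsto\tau_p(K)$ for
some knot $K$.
\end{cor}

\begin{proof}
The functions which occur form a group. This group contains the constants,
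because of the trefoil. By Proposition~\ref{prop:Moore}, it then contains
the indicator function of each prime. These generate the almost constant
functions.
\end{proof}

\section{Satellites}\label{sec:Satellites}

To lower the genus of these examples, we need to estimate $\tau$ of some
satellites over an arbitrary field. We use filtered cobordism maps, in the
spirit of~\cite{Tau,HR}. Fix $p\in\Char$. In this section all coefficients
are in $\F_p$, and $\tau=\tau_p$.

\begin{lemma}\label{lemma:Trace}
If $\tau(L)\geq2$, then the two-handle cobordism from $S^3$ to
$S^3_1(L)$ induces a non-zero map on $\HFa$ in some
$\mathrm{Spin}^c$ structure.
\end{lemma}

\begin{proof}
Let $C=CFK^\infty(S^3,L)$, and put
$\widehat A_s=C\{\max(i,j-s)=0\}$ and $\widehat B_s=C\{i=0\}$. We use the
hat version of the integer surgery formula~\cite[Theorem~1.1]{Integer},
which is the case $\delta=0$ of the proof given there. For $n>0$ and $b$
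large, it identifies $\HFa(S^3_n(L))$ with the homology of the mapping
cone of a map
$$\bigoplus_{-b\leq s\leq b}\widehat A_s\longrightarrow
\bigoplus_{-b+n\leq s\leq b}\widehat B_s,$$
whose components are $v_s\colon\widehat A_s\to\widehat B_s$ and
$h_s\colon\widehat A_s\to\widehat B_{s+n}$.

The map $v_s$ factors through $\Filt(L,s)$, and it restricts to the
inclusion on the subcomplex $\Filt(L,s-1)\subset\widehat A_s$. So there is
an integer $\nu\in\{\tau(L),\tau(L)+1\}$ such that $v_s$ is non-zero on
homology exactly when $s\geq\nu$. By the symmetry exchanging $i$ and $j$,
the map $h_s$ is non-zero on homology exactly when $s\leq-\nu$.

Let $n$ be $1$ or $2$. Since $\nu\geq2$, no two of these non-zero maps
share a source or a target. Each target is one-dimensional, so the total
rank is $2(b-\nu+1)$. There is one fewer target for $n=2$ than for $n=1$,
and hence
$$\dim\HFa(S^3_2(L))=\dim\HFa(S^3_1(L))-1.$$
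It follows that the first map in the exact triangle~\cite{HolDiskTwo}
$$\HFa(S^3)\longrightarrow\HFa(S^3_1(L))\longrightarrow
\HFa(S^3_2(L))\longrightarrow\HFa(S^3)$$
is non-zero. That map is a signed sum of the maps in the statement.
\end{proof}

\begin{lemma}\label{lemma:Monotone}
Let $\gamma\subset S^3-K$ be a $\pm1$-framed knot having linking number
zero with $K$, and let $Y$ be the result of surgery on $\gamma$. Suppose
that $K$ lies in a ball in $Y$, where it has knot type $K'$. If the
two-handle cobordism induces a non-zero map $\HFa(S^3)\to\HFa(Y)$ in some
$\mathrm{Spin}^c$ structure, then $\tau(K)\geq\tau(K')$.
\end{lemma}

\begin{proof}
Since the linking number vanishes, the chain map of the cobordism respects
the knot filtrations~\cite[Proposition~8.1]{Knots}. So some non-zero class
in $\HFa(Y)$ is represented in filtration level $\tau(K)$.
By~\cite[Theorem~7.1]{Knots}, the filtered complex of $(Y,K)$ is the
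tensor product of that of $K'$ with $\CFa(Y)$, placed in level zero. In
this product, no non-zero class is represented below level $\tau(K')$.
\end{proof}

Let $\eta\subset S^3-K$ be an unknot having linking number zero with $K$.
Write $K(\pm1)$ for the image of $K$ in $S^3_{\pm1}(\eta)\cong S^3$. Given
a knot $L$, glue the exteriors of $\eta$ and $L$, matching the meridian of
each with the longitude of the other. The result is $S^3$, and we write
$K(L)$ for the image of $K$ in it.

\begin{prop}\label{prop:Satellite}
We have $\tau(K(1))\geq\tau(K)\geq\tau(K(-1))$. Moreover,
\begin{align*}
\tau(K(L))&\geq\tau(K(1))&&\text{if }\tau(L)\geq2,\\
\tau(K(L))&\leq\tau(K(-1))&&\text{if }\tau(L)\leq-2.
\end{align*}
\end{prop}

\begin{proof}
By the blow-up formula~\cite{Four}, the $-1$-framed two-handle along
$\eta$ induces an isomorphism on $\HFa$ in a suitable $\mathrm{Spin}^c$
structure. So Lemma~\ref{lemma:Monotone} gives $\tau(K)\geq\tau(K(-1))$.

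Next, suppose that $\tau(L)\geq2$. Let $\gamma$ be the curve of slope
$$\mu_\eta+\lambda_\eta=\lambda_L+\mu_L$$
on the torus between the two exteriors, framed by that torus. As a framed
knot in $S^3$, it is $L$ with framing $1$. Its linking number with $K(L)$
is zero, since $K$ is null-homologous in the exterior of $\eta$. Surgery
on $\gamma$ amounts to attaching a two-handle along $\gamma$ to each of
the two exteriors, and gluing the resulting boundary spheres. This
produces $S^3_1(L)\#S^3_1(\eta)$, with the knot lying in the second
summand as $K(1)$. Lemmas~\ref{lemma:Trace} and~\ref{lemma:Monotone} give
$\tau(K(L))\geq\tau(K(1))$.

The other two inequalities follow by taking mirror images.
\end{proof}

\section{Knots of genus one}\label{sec:GenusOne}

Let $K\cup\eta_1\cup\eta_2$ be the Borromean rings. Since
$\eta_1\cup\eta_2$ is an unlink, we can apply the operations of
Section~\ref{sec:Satellites} along $\eta_1$ and $\eta_2$ independently.
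Extending the notation of~\cite[Section~9]{Knots}, write $B(s_1,s_2)$ for
the resulting knot. Here each $s_i$ is a knot, or $\pm1$, or the symbol
$\infty$, which means that $\eta_i$ is erased.

If either $s_i$ is $\infty$, we obtain the unknot. The knot $B(1,1)$ is
the right-handed trefoil, and $B(-1,-1)$ is the left-handed trefoil. The
unknot $K$ bounds a genus one surface disjoint from $\eta_1\cup\eta_2$,
and the satellite operations do not change its Seifert form. So for any
knots $L_1$ and $L_2$, the knot $B(L_1,L_2)$ has genus at most one and
Alexander polynomial $1$.

\begin{prop}\label{prop:GenusOne}
Every almost constant function $f\colon\Char\to\{-1,0,1\}$ has the form
$f(p)=\tau_p(B(L_1,L_2))$.
\end{prop}

\begin{proof}
By Corollary~\ref{cor:AllFunctions}, there are knots $L_1$ and $L_2$ with
$$(\tau_p(L_1),\tau_p(L_2))=\begin{cases}
(2,2)&\text{if }f(p)=1,\\
(2,-2)&\text{if }f(p)=0,\\
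(-2,-2)&\text{if }f(p)=-1.\end{cases}$$
We apply Proposition~\ref{prop:Satellite} to one variable at a time. If
$f(p)=1$, then
$$\tau_p(B(L_1,L_2))\geq\tau_p(B(1,L_2))\geq\tau_p(B(1,1))=1,$$
and equality holds by the genus bound. The case $f(p)=-1$ is symmetric. If
$f(p)=0$, then
\begin{align*}
\tau_p(B(L_1,L_2))&\geq\tau_p(B(1,L_2))\geq\tau_p(B(\infty,L_2))=0,\\
\tau_p(B(L_1,L_2))&\leq\tau_p(B(L_1,-1))\leq\tau_p(B(L_1,\infty))=0.
\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Tau}]
The condition is necessary by Lemma~\ref{lemma:Generic}. Conversely, let
$f$ be almost constant and put $m=\max|f|$. For $i=1,\dots,m$, let $f_i(p)$
be the sign of $f(p)$ if $|f(p)|\geq i$, and zero otherwise. Each $f_i$ is
almost constant, and $f=\sum f_i$. Realize the $f_i$ by
Proposition~\ref{prop:GenusOne}, and take the connected sum. This knot
realizes $f$, and it has Alexander polynomial $1$ and genus at most $m$.
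Its genus is at least $m$, by the genus bound for $\tau_p$.
\end{proof}

The passage to homology spheres uses a standard consequence of the large
surgery formula. We include the argument to make clear that it holds in
every characteristic.

\begin{lemma}\label{lemma:DSurgery}
If $K$ has genus at most one, then $d_p(S^3_{-1}(K))$ is $2$ when
$\tau_p(K)=-1$, and is $0$ otherwise.
\end{lemma}

\begin{proof}
Over $\F_p$, choose a reduced model $C$ for $CFK^\infty(S^3,K)$. It is
supported where $|j-i|\leq1$. For a knot of genus at most one, the
coefficient $-1$ is already large:
by~\cite[Theorem~4.1, Corollary~4.2 and Remark~4.3]{Knots}, the graded
$\F_p[U]$-module $HF^+(S^3_{-1}(K))$ is the homology of
$C\{i\geq0,\,j\geq0\}$, with no shift in degree. Consider the exact
sequence
$$0\to C\{i=0,\,j=-1\}\to C\{i\geq0\}\to C\{i\geq0,\,j\geq0\}\to0.$$
The middle term has homology $HF^+(S^3)$, a tower whose lowest element is
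in degree zero. The correction term is the least degree in which this
tower has non-zero image. The first term is $\Filt(K,-1)$, and its
homology maps to the tower through $\HFa(S^3)$. So only the lowest element
of the tower can die in the quotient, and it does so exactly when
$\tau_p(K)=-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Necessity was established in Section~\ref{sec:Prelim}. If $f$ is almost
constant with values in $\{0,2\}$, apply Proposition~\ref{prop:GenusOne}
to $-f/2$, and then use Lemma~\ref{lemma:DSurgery}. Such functions
generate the group of even-valued almost constant functions. The general
case therefore follows by taking connected sums and reversing
orientations.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Independent}]
The almost constant functions $\Char\to\Z$ form a free Abelian group. A
basis consists of the constant function $1$ and the indicator functions of
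the primes, and the evaluations at the points of $\Char$ are linearly
independent on this group. Knots with Alexander polynomial $1$ are
topologically slice~\cite{FQ}. So Theorems~\ref{thm:Tau} and~\ref{thm:D}
show that both families map onto this group, and a surjection onto a free
Abelian group splits.
\end{proof}

\end{document}
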